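# Decoupling of the higher observables for monopoles on four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, on a four-manifold with $b_2^+>1$, a one-cycle drops out of all Seiberg–Witten invariants if it lifts to a torsion element of an Alexander module. The proof rests on a congruence between the invariants of the manifold and those of its cyclic coverings. Together with the recent simple type theorem, this eliminates all the higher families of observables of the topological monopole theory. It also gives a sharp bound on the ghost number in terms of the fundamental group, and the adjunction inequality for every surface of positive genus, with no condition on $b_1$.

He, Li and Wang [1] have recently settled the simple type conjecture for Witten's monopole equations [2]. For the topological quantum field theory which Labastida and Mariño [3] attached to these equations, their theorem means that any correlation function containing the scalar field $\phi$ vanishes when $b_2^+>1$. This does not dispose of the observables of [3]. They come in families labeled by an integer $n\geq 1$, and they involve the ghost one-form $\psi$ and the curvature $F$ through terms without $\phi$, such as $\int\psi\wedge\psi$, $\int\psi\wedge F$ and $\int\psi\wedge\psi\wedge F$. Nor can $\psi$ be set to zero, since its integral along the circle has expectation value $\pm1$ on $K3\#(S^1\times S^3)$ [4]. Two questions are therefore left: whether the families $n\geq2$ give the new invariants hoped for in [3], and on which manifolds $\psi$ can contribute.

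In this paper we answer the first question in the negative, and we show that the second is constrained by the fundamental group. Throughout, $X$ is a closed, connected, oriented, smooth four-manifold with $b_2^+>1$. A primitive class $b\in H^1(X;\mathbf Z)$ defines an infinite cyclic covering $X_b$, and $H_1(X_b;\mathbf Q)$ is a module over $\mathbf Q[t,t^{-1}]$, the Alexander module. Let $T_b\subset H_1(X;\mathbf Q)$ be the image of its torsion submodule, and let $T=\sum_b T_b$. This subspace depends only on $\pi_1(X)$. Our main result is that
$$
\langle \gamma\, z\rangle_{X,\mathfrak s}=0\qquad\text{for all }\gamma\in T, \tag{1}
$$
where $\gamma$ stands for the operator $\int_\gamma\psi$, $z$ is any product of observables and $\mathfrak s$ is any ${\rm Spin}^c$ structure. The proof of (1) is independent of [1], which enters only when we draw the consequences.

Vanishing theorems for loop operators have so far required additional geometric input. Taubes [5] showed that they all vanish on symplectic manifolds (see [6, Remark 2.4]). The inequalities of Ozsváth and Szabó [4] eliminate loops lying on suitable surfaces of small genus. Elsewhere their vanishing has been taken as a hypothesis [7, 8]. Congruences for free actions of finite groups go back to Ruan and Wang [9] and Nakamura [10], and were developed for $b_1=0$ by Baraglia [11]. Our formula (9) extends that idea to loop insertions, and its use here was suggested by the trace formulas of Frøyshov [12] and Zemke [13]. The essential new step is formula (10), which trades an invariant loop for a high power of $\phi$ on the covering. The strategy of testing an auxiliary manifold against an adjunction inequality appears in [6].

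We begin with the count to which a Mathai–Quillen integral reduces, and with its behavior under a finite symmetry. A *counting problem* consists of a smooth section $s$ of a Hilbert bundle over a separable Hilbert manifold $Z$, and a smooth map $h$ from $Z$ to a torus. We require that the solutions of $s=0$, $h=0$ form a compact set, that the linearization $D$ be Fredholm of index zero, and that the line bundle $\det D$ be oriented. A small generic perturbation leaves finitely many solutions, each with a sign. Their signed number $\#$ does not depend on the perturbation.

Let $p$ be an odd prime, and let $G=\mathbf Z_p$ act on all these data, preserving the orientation. At a fixed solution we can write $D=D^G\oplus D^\perp$, where $D^G$ acts on the invariant vectors. A real representation of $G$ without invariant vectors has a canonical complex structure, in which the generator has eigenvalues $e^{2\pi il/p}$ with $1\le l\le (p-1)/2$. Equivariant maps are complex linear for this structure. Hence $\det D^\perp$ is canonically oriented, and $\det D^G$ inherits an orientation.

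Suppose that there are finitely many fixed solutions, that $D^G$ is invertible at each of them, and that at each of them
$$
{\rm ind}_G D=[\ker D]-[{\rm coker}\,D]=0 \tag{2}
$$
as a virtual real representation. Then
$$
\#\equiv\sum_{\text{fixed solutions}}{\rm sign}\,D^G \pmod p. \tag{3}
$$

To prove this, take equivariant local coordinates $v$ and an equivariant trivialization around a fixed solution. By (2) there is an equivariant operator $K$ of finite rank which maps $\ker D$ isomorphically onto a complement of the image of $D$ and vanishes on a complement of $\ker D$. It kills the invariant vectors, because $D^G$ is invertible. Add to the equations the term $\epsilon f(\|v\|^2)Kv$, where $\epsilon$ is small and $f$ is a cutoff function equal to one near zero.

The equations on $Z^G$ are unchanged. The fixed solution becomes regular, and its sign is ${\rm sign}\,D^G$, since $D^\perp+\epsilon K$ is complex linear and invertible. When this has been done at every fixed solution, the other solutions form a compact set on which $G$ acts freely. A small generic perturbation pulled back from $(Z\setminus Z^G)/G$ and supported near this set makes them regular. They then come in orbits of $p$ points with equal signs, and (3) follows.

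We now turn to monopoles, for whose standard properties we refer to [14]. Fix a metric, a homology orientation and a ${\rm Spin}^c$ structure $\mathfrak s$ on $X$. A configuration consists of a ${\rm Spin}^c$ connection $A$ and a positive spinor $M$, and a gauge transformation acts by $u(A,M)=(A-u^{-1}du,\,uM)$. After Sobolev completion, the gauge classes with $M\not\equiv0$ form a connected Hilbert manifold $\mathcal B$. The equations define a section
$$
s_\eta(A,M)=\big(F_A^+-q(M)-i\eta,\ D_AM\big) \tag{4}
$$
of a Hilbert bundle over $\mathcal B$, where $q$ is the usual quadratic map and $\eta$ is a self-dual two-form. The zero set $\mathcal M$ is compact whenever there are no solutions with $M\equiv0$. For generic $\eta$ it is a closed oriented manifold of dimension $d=(c_1(\mathfrak s)^2-2\chi-3\sigma)/4$.

A point $x\in X$ defines a line bundle $\mathcal L_x$ over $\mathcal B$ through the character $u\mapsto u(x)$. The class $U=c_1(\mathcal L_x)$ represents $\phi$. To represent $\psi$, fix a connection $A_0$ and let $\alpha$ be the $L^2$ projection of $(A-A_0)/2\pi i$ onto the closed one-forms. For $\gamma$ in $H(X)=H_1(X;\mathbf Z)/{\rm torsion}$, put
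$$
h_\gamma=\int_\gamma\alpha\ :\ \mathcal B\longrightarrow\mathbf R/\mathbf Z. \tag{5}
$$
This map depends only on the homology class of $\gamma$. We also write $\gamma$ for the pullback by $h_\gamma$ of the generator of $H^1(\mathbf R/\mathbf Z)$.

We define the correlation functions by their localized form. For $z\in\mathbf Z[U]\otimes\Lambda^*H(X)$, the integer $\langle z\rangle_{X,\mathfrak s}$ is the value of $z$ on $[\mathcal M]$. These are the Seiberg–Witten invariants, and we extend them linearly over $\mathbf Q$.

The proof of (1) will use the following case of [4, Theorem 1.4]. Let $\Sigma$ be a connected, oriented, embedded surface of genus $g>0$, with non-torsion homology class and $\Sigma\cdot\Sigma\geq0$. If $\langle U^kz\rangle_{X,\mathfrak s}\neq0$ for some $z$, then
$$
|c_1(\mathfrak s)\cdot\Sigma|+\Sigma\cdot\Sigma+2k\le 2g-2. \tag{6}
$$

Fix a primitive class $b$ and an odd prime $p$ which does not divide the order of the torsion subgroup of $H^2(X;\mathbf Z)$. Let $\pi:\tilde X=X_b/\langle t^p\rangle\to X$ be the associated connected covering, with group $G$ generated by $t$. We pull back the metric, $\mathfrak s$, $A_0$ and a generic $\eta$, and mark objects on $\tilde X$ with a tilde. Clearly $b_2^+(\tilde X)\geq b_2^+(X)>1$. There are no solutions with vanishing spinor on $\tilde X$, because averaging the connection over $G$ would give one on $X$. Thus $\tilde{\mathcal M}$ is compact, although it need not be regular.

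Pullback identifies $\mathcal B$ with the fixed set of $G$:
$$
\tilde{\mathcal B}^G=\mathcal B. \tag{7}
$$
Indeed, if a gauge class is fixed, $t$ has a lift to the spinor bundles which preserves a representative. The $p$-th power of this lift is a gauge transformation fixing a configuration with nonzero spinor, so it is the identity. The configuration therefore descends to a ${\rm Spin}^c$ structure $\mathfrak s'$ on $X$ with $\pi^*\mathfrak s'\cong\pi^*\mathfrak s$. The transfer shows that $p(\mathfrak s'-\mathfrak s)=0$, and so $\mathfrak s'=\mathfrak s$.

Conversely, a gauge transformation relating two pulled-back configurations is unique, hence invariant, and it descends to $X$. The invariant part of a Coulomb slice on $\tilde X$ is the Coulomb slice on $X$. So (7) is a diffeomorphism, and it identifies the invariant part of $\tilde s_\eta$ with $s_\eta$.

The equivariant index of the linearized monopole equations at a fixed solution is
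$$
{\rm ind}_G\,(d\tilde s_\eta)=d\cdot\mathbf R[G]. \tag{8}
$$
To see this, complexify the gauge-fixed elliptic operator. Its component in any character of $G$ is the corresponding operator on $X$ twisted by a flat line bundle, and by the index theorem it has index $d$.

We can now compare the correlation functions of $X$ and $\tilde X$. A class $\zeta\in H(X)$ with $b(\zeta)=0$ has lifts $\tilde\zeta\in H(\tilde X)$, by which we mean classes with $\pi_*\tilde\zeta=\zeta$. For a monomial $z=U^k\zeta_1\cdots\zeta_m$ with all $b(\zeta_a)=0$, choose any lifts and put
$$
N(z)=U^{pk}\prod_{a=1}^m\ \prod_{l=0}^{p-1}t^l\tilde\zeta_a .
$$
The first congruence is
$$
\langle N(z)\rangle_{\tilde X,\tilde{\mathfrak s}}\equiv\pm\langle z\rangle_{X,\mathfrak s}\pmod p. \tag{9}
$$
For the second, let $\delta$ be an embedded loop with $b(\delta)=1$. Its preimage $\tilde\delta$ is a single invariant loop, and $\pi_*\tilde\delta=p\delta$. Let $\tilde\gamma\in H(\tilde X)$ be an *invariant* class, and put $\gamma=\pi_*\tilde\gamma$. Then
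$$
\langle U^{p-1}\,\tilde\gamma\,\tilde\delta\,N(z)\rangle_{\tilde X,\tilde{\mathfrak s}}\equiv\pm\langle\gamma\,\delta\,z\rangle_{X,\mathfrak s}\pmod p. \tag{10}
$$
In both formulas we assume that the monomial on the right has degree $d$ and that its one-cycles are linearly independent. Otherwise the right side is zero and we have no need of them.

Let us prove (10), for which $d=2k+m+2$. Choose $x$ on $\delta$, and a section $w$ of $\mathcal L_x^{\oplus k}$ over $\mathcal B$ whose restriction to $\mathcal M$ is transverse to zero. Consider the map
$$
(h_\delta,h_\gamma,h_{\zeta_1},\dots,h_{\zeta_m}):\ \mathcal M\cap w^{-1}(0)\longrightarrow(\mathbf R/\mathbf Z)^{m+2}.
$$
Since the cycles are independent, adding a harmonic form to $A_0$ translates this map by an arbitrary constant. By Sard's theorem we may therefore assume that the $p$ points $(j/p,0,\dots,0)$ are regular values. Their preimages $\mathcal M_j$ are finite, and the signed number of points of $\mathcal M_0$ is $\pm\langle\gamma\delta z\rangle_{X,\mathfrak s}$.

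On the covering, $h_{\tilde\delta}$ is an invariant submersion, and we take $Z=h_{\tilde\delta}^{-1}(0)\subset\tilde{\mathcal B}$. On the fixed set one has $h_\beta=h_{\pi_*\beta}$ for every $\beta\in H(\tilde X)$. Consequently
$$
Z^G=\bigsqcup_{j=0}^{p-1}\{h_\delta=j/p\}. \tag{11}
$$
We need an insertion which singles out the component $j=0$. Let $x_l=t^lx_0$, $l\in\mathbf Z_p$, be the preimages of $x$, which occur in this order along $\tilde\delta$. The bundle $\mathcal F=\bigoplus_l\mathcal L_{x_l}$ is equivariant. In it consider the vectors $(v_l)$ which satisfy
$$
v_{l+1}=\exp\Big(-2\pi i\int_{x_l}^{x_{l+1}}\alpha\Big)\,v_l,\qquad l\in\mathbf Z_p, \tag{12}
$$
the integrals being taken along the arcs of $\tilde\delta$. A gauge transformation multiplies the exponential by $u(x_{l+1})/u(x_l)$, so these conditions are gauge invariant. They have nonzero solutions precisely when $h_{\tilde\delta}=0$. They therefore define an equivariant line subbundle $\mathcal P\subset\mathcal F$ over $Z$.

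Put $\mathcal Q=\mathcal F/\mathcal P$. If the action of $G$ is forgotten, $\mathcal Q$ is isomorphic to $\mathcal L_{x_1}\oplus\cdots\oplus\mathcal L_{x_{p-1}}$, and its Euler class is $U^{p-1}$. Over the $j$-th component of (11) we have $\mathcal F=\mathcal L_x\otimes\mathbf C[G]$, and $\mathcal P$ is given by $v_l=e^{-2\pi ijl/p}v_0$. Hence
$$
\mathcal Q\cong\mathcal L_x\otimes(\mathbf C[G]/\mathbf C)\quad(j=0),\qquad\qquad \mathcal Q^G\cong\mathcal L_x\quad(j\neq0). \tag{13}
$$
Every equivariant section of $\mathcal Q$ vanishes on the component $j=0$, where there are no nonzero invariant vectors. On the other components we can prescribe nonzero invariant values at the finitely many points of $\mathcal M_1\cup\dots\cup\mathcal M_{p-1}$. Extending these values and averaging over $G$ gives an equivariant section $y$ of $\mathcal Q$. In the same way, since $\mathcal F^G=\mathcal L_x$ over $Z^G$, we extend $w$ to an equivariant section $\tilde w$ of $\mathcal F^{\oplus k}$.

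Consider now the equivariant problem on $Z$ given by
$$
\tilde s_\eta=0,\qquad \tilde w=0,\qquad y=0,\qquad h_{\tilde\gamma}=0,\qquad h_{t^l\tilde\zeta_a}=0. \tag{14}
$$
The group permutes the last $pm$ equations, and it fixes $h_{\tilde\gamma}$ because $\tilde\gamma$ is invariant. The solution set is closed in $\tilde{\mathcal M}$, hence compact, and the index is $pd-1-2pk-2(p-1)-1-pm=0$.

To compute the count, forget $G$, extend the finite-rank bundles and their sections to $\tilde{\mathcal B}$, and regard $h_{\tilde\delta}=0$ as one more equation. A small generic change of $\pi^*\eta$, of the sections and of the values of the maps $h$ then shows that the count is, up to sign, the left side of (10).

By the choice of $y$, the fixed solutions of (14) are exactly the points of $\mathcal M_0$. At each of them $D^G$ is the linearization of the equations defining $\mathcal M_0$, so it is invertible. By (8) and (13),
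$$
{\rm ind}_GD=d\,\mathbf R[G]-\mathbf R-2k\,\mathbf R[G]-2\big(\mathbf R[G]-\mathbf R\big)-\mathbf R-m\,\mathbf R[G]=0. \tag{15}
$$
The subtracted terms come, in order, from $h_{\tilde\delta}$, $\tilde w$, $y$, $h_{\tilde\gamma}$ and the $h_{t^l\tilde\zeta_a}$.

It remains to compare signs. The determinant line of the monopole operator of $X$ is defined on all of $\mathcal B$, and so is the orientation which it inherits from $\tilde X$. Since $\mathcal B$ is connected, this orientation differs from the original one by an overall sign. On the component $j=0$, each of the remaining finite-dimensional terms is either a constant representation or the product of one with $\mathcal L_x$. These terms also contribute a sign which does not depend on the point. Thus (3) gives (10).

For (9), take $Z=\tilde{\mathcal B}$ and omit $\delta$, $\gamma$ and $\mathcal Q$ from the construction. By (7), the fixed solutions are those counted by $\langle z\rangle_{X,\mathfrak s}$. The equivariant index is $(d-2k-m)\mathbf R[G]=0$, and the signs are compared in the same way.

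Formula (10) can be checked on $T^2\times S^2$. Here $b_2^+=1$, but the proof applies if one uses the pulled-back chamber. There is a ${\rm Spin}^c$ structure with moduli space $T^2$, whose pullback has moduli space ${\rm Sym}^p(T^2)$ [4, §2.2]. The latter is a $\mathbf{CP}^{p-1}$ bundle over the Jacobian. Taking for $\gamma$ and $\delta$ the generators of $H_1(T^2)$, one finds that both sides of (10) are $\pm1$.

To deduce (1) we need two topological facts. The first is that, for fixed $b$, the coverings $\tilde X$ all contain a surface satisfying the hypotheses of (6), with genus independent of $p$.

Since $b$ is primitive, it is dual to a connected non-separating hypersurface $Y$. Let $V\subset H_2(X;\mathbf Q)$ be the image of $H_2(Y;\mathbf Q)$. It is isotropic, because $Y$ can be pushed off itself. By the exact sequence of the pair $(X,X\setminus Y)$ and Poincaré duality on $Y$, the image of $H_2(X\setminus Y;\mathbf Q)$ is $V^\perp$. If $V\neq0$, this image contains a nonzero class of square zero. If $V=0$, it is all of $H_2(X;\mathbf Q)$ and contains a class of positive square.

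In either case, a multiple of the class is represented by an embedded surface in the connected manifold $X\setminus Y$. By adding tubes we make this surface connected and of genus $g>0$. It lifts to every $\tilde X$, with the same genus and self-intersection. The lift is non-torsion because its projection is. Applying (6) to $\tilde X$, we obtain
$$
\langle U^{p-1}\tilde z\rangle_{\tilde X,\tilde{\mathfrak s}}=0\qquad\text{for all }\tilde z,\ \text{ if } p>g. \tag{16}
$$

The second fact is that a class $\gamma\in T_b$ has an invariant lift for all large $p$. After multiplying $\gamma$ by a nonzero integer, we may assume that it is the projection of an integral class $\hat\gamma$ on $X_b$ which is killed rationally by a polynomial $P(t)\neq0$. The image $\tilde\gamma\in H(\tilde X)$ of $\hat\gamma$ is killed by both $P(t)$ and $t^p-1$. The polynomial $(t^p-1)/(t-1)$ is irreducible over $\mathbf Q$, so it is prime to $P$ when $p-1>\deg P$. For these primes $(t-1)\tilde\gamma=0$.

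Now take a basis of $H(X)$ consisting of a class $\delta$ with $b(\delta)=1$ and a basis of $\ker b$. By linearity it is enough to consider $\langle\gamma z\rangle$ and $\langle\gamma\delta z\rangle$, where $\gamma\in T_b$ is as above and $z$ is a monomial in $U$ and in elements of $\ker b$. Note that $b(\gamma)=0$.

For $\langle\gamma z\rangle$ we use (9), choosing the invariant lift $\tilde\gamma$. Then $N(\gamma z)$ contains the $p$-th power of the odd class $\tilde\gamma$, and it vanishes. For $\langle\gamma\delta z\rangle$ we use (10), whose left side vanishes by (16). In both cases the correlation function on $X$ is an integer divisible by every sufficiently large prime, so it is zero. This completes the proof of (1).

To apply (1) we must know how large $T$ is. First, it contains all cap products:
$$
b\cap S\in T\qquad\text{for }b\in H^1(X;\mathbf Q),\ S\in H_2(X;\mathbf Q). \tag{17}
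$$
We may assume that $S$ is an embedded surface and that $b$ is primitive. Represent $b$ by a map $f:X\to\mathbf R/\mathbf Z$ such that $0$ is a regular value of $f|_S$, and lift it to $\hat f:X_b\to\mathbf R$. The cycle $S\cap f^{-1}(0)$ represents $\pm b\cap S$, and it lifts to a cycle $\hat\gamma\subset\hat f^{-1}(0)$. The preimage of $S$ in $\hat f^{-1}[0,1]$ has boundary $\pm(t-1)\hat\gamma$, so $\hat\gamma$ is torsion. In view of (17), the example of $T^2\times S^2$ shows that the hypothesis $b_2^+>1$ cannot be dropped from (1).

Second, let $\rho_b$ be the rank of the Alexander module. The exact sequence of the covering identifies $H_1(X_b;\mathbf Q)/(t-1)$ with $\ker b\subset H_1(X;\mathbf Q)$. The module is the direct sum of its torsion submodule and a free module, and therefore
$$
\dim T_b=b_1-1-\rho_b. \tag{18}
$$

We come to the observables. From here on we also use [1, Theorem 1.2], which states that $\langle Uz\rangle_{X,\mathfrak s}=0$ for all $z$ and $\mathfrak s$. Together with (1), it shows that the correlation functions vanish on the ideal $I$ generated by $U$ and $T$.

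The operators of [3] can be written as
$$
\mathcal O_i(n,\gamma_i)=\int_{\gamma_i}(\phi+\psi+F)^n,\qquad 0\le i\le4, \tag{19}
$$
where $\gamma_i$ is an $i$-cycle. Their ghost number is $2n-i$. The three fields represent the Künneth components of the curvature of the universal bundle over $\mathcal B\times X$. Up to normalizations which play no role, these components are $U$, $\sum_ae_a\otimes e^a$ and $c_1(\mathfrak s)/2$, where $e_a$ and $e^a$ are dual bases of $H_1$ and $H^1$.

Suppose that $n\geq2$ and $r=2n-i>0$. If $i<n$, every term of (19) contains $U$. Otherwise the only term without $U$ is a multiple of
$$
\int_{\gamma_i}\psi^rF^{i-n}=\sum\pm\, e_{a_1}\cdots e_{a_{r-1}}\cdot\Big(\big(e^{a_1}\cdots e^{a_{r-1}}F^{i-n}\big)\cap\gamma_i\Big).
$$
If $r\geq2$, the last factor is the cap product of $e^{a_1}$ with a two-cycle. If $r=1$, then $n=2$ and $i=3$. Writing $\gamma_3=b\cap[X]$, the last factor is then $\pm b\cap(F\cap[X])$. In both cases it lies in $T$ by (17). We conclude that
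$$
\langle\mathcal O_i(n,\gamma_i)\,z\rangle_{X,\mathfrak s}=0\qquad\text{for all }z,\ \text{ if } n\geq2\text{ and }2n>i. \tag{20}
$$

Among the remaining operators, $\mathcal O_0(1,x)=U$ decouples, while $\int_{\gamma_2}F$ and $\int_XF\wedge F$ are numbers fixed by $c_1(\mathfrak s)$. Only $\int_\gamma\psi$ survives, and it depends on $\gamma$ only modulo $T$. All the correlation functions in the sector $\mathfrak s$ are thus given by a single alternating $d$-form on $H_1(X;\mathbf Q)/T$.

Put $\nu=b_1-\dim T$. If some correlation function in the sector $\mathfrak s$ is nonzero, then by (17) and (18)
$$
d\le\nu,\qquad \nu\le\dim\{a\in H^1(X;\mathbf Q):a\cup H^1=0\},\qquad \nu\le1+\rho_b\ \text{ for all }b. \tag{21}
$$
When $\nu=0$ only the partition functions with $d=0$ remain. The manifold then has simple type in the strong sense of [8], whatever its smooth structure.

This happens for two large classes of groups. The vanishing of a cup product of classes in $H^1$ depends only on $\pi_1$, because $H^2(\pi_1)\to H^2(X)$ is injective. By the hard Lefschetz theorem, $\nu=0$ whenever $\pi_1(X)$ is the fundamental group of some compact Kähler manifold.

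For the second class, recall that a group is called large if a subgroup of finite index maps onto a non-abelian free group. A finitely presented group with $\rho_b>0$ for some $b$ is large, by a theorem of Howie [15] (see [16, Theorem 2.1]). If $\pi_1(X)$ is not large, (18) gives $T_b=\ker b$ for all $b$. Hence $\nu=0$ whenever $b_1\neq1$ and $\pi_1(X)$ is not large. This includes all amenable groups with $b_1\neq 1$.

The bound $d\le\nu$ is attained for every value of $\nu$. By [4, Proposition 2.2], if $X'$ is obtained from $X$ by surgery on a null-homologous two-sphere and $\gamma$ is the core of the new $S^1\times D^3$, then
$$
\langle\gamma z\rangle_{X',\mathfrak s'}=\pm\langle z\rangle_{X,\mathfrak s} \tag{22}
$$
for the induced structure $\mathfrak s'$. Let $X_0$ have $\nu=0$ and a nonzero partition function, as $K3$ and $T^4$ do. By (22), $X_0\#r(S^1\times S^3)$ has a nonzero correlation function with $d=r$. Its subspace $T$ contains $T(X_0)=H_1(X_0;\mathbf Q)$, so $d=\nu=r$.

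Our result also removes the last hypothesis from the adjunction inequality. If some correlation function in the sector $\mathfrak s$ is nonzero, then every connected, oriented, embedded surface of genus $g>0$ satisfies
$$
|c_1(\mathfrak s)\cdot\Sigma|+\Sigma\cdot\Sigma\le2g-2. \tag{23}
$$
For $\Sigma\cdot\Sigma\geq0$ this is (6), or is trivial if the class is torsion. Suppose that $\Sigma\cdot\Sigma<0$ and that (23) fails. The left side is even, so it equals $2g+2k$ with $k\geq0$. Orient $\Sigma$ so that $c_1(\mathfrak s)\cdot\Sigma>0$, and let $\beta_1,\dots,\beta_{2g}$ be the images in $H(X)$ of a symplectic basis of $H_1(\Sigma)$. Then [8, Theorem 1.3] states that
$$
\langle z\rangle_{X,\mathfrak s}=\Big\langle U^k\prod_{l=1}^g(U-\beta_l\beta_{g+l})\,z\Big\rangle_{X,\,\mathfrak s+{\rm PD}(\Sigma)}. \tag{24}
$$
Modulo $U$ the product is $\pm\beta_1\cdots\beta_{2g}$, which is zero if the $\beta_l$ are linearly dependent. If they are independent, choose $b\in H^1(X;\mathbf Q)$ equal to one on $\beta_{g+1}$ and to zero on the others. Then $\beta_1=\pm b\cap[\Sigma]\in T$. In both cases the product lies in $I$, so (24) vanishes for all $z$, a contradiction.

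In [8], (23) was obtained under the assumption of strong simple type. Combining (24) with [1] alone gives it for $b_1<2g$, and in general gives only the bound $2g$.

A last consequence concerns links of two-spheres. Let $X$ have a nonzero partition function, and take $r\geq2$ disjoint, smoothly embedded, null-homologous two-spheres in $X$. Then the fundamental group of their complement is large. Indeed, each sphere is null-homologous in the complement of the others, since $H_1(S^2)=0$, so (22) can be applied $r$ times. The resulting manifold has the fundamental group of the complement, and it has $b_1\geq\nu\geq r\geq2$.

This statement fails for locally flat spheres. Surgery on two generating loops of $T^2\times S^2$, with framings which preserve a spin structure, gives a manifold homeomorphic to $S^2\times S^2$ [17]. It contains two disjoint null-homologous spheres whose complement has fundamental group $\mathbf Z^2$. By Freedman's classification, such a pair exists topologically in every simply connected $X$ whose intersection form splits off a hyperbolic plane. If $X$ has a nonzero partition function, no such pair is smooth.

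Several questions remain. We have used only cyclic coverings, and we do not claim that $d=\nu$ can be realized for every group. The examples suggest that a nonzero correlation function of $d$ loops might force a free factor of rank $d$ in the rational nilpotent completion of $\pi_1(X)$. A proof along the present lines would need a stronger form of (10) for non-abelian $p$-groups, which we do not have. It would also be interesting to find the counterpart of (10) for Donaldson theory and for non-abelian monopoles, where the moduli spaces are not compact and (3) does not apply directly.
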